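\documentclass[11pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\RP}{\mathbb{R}P^4}
\newcommand{\tw}{\mathbin{\tilde{\times}}}

\title{On the trisection genus of exotic PL $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spreer and Tillmann proved that the $K3$ surface has trisection genus $22$. We show that the same holds for infinitely many exotic $K3$ surfaces. More generally, trisection genus and second Betti number agree for the knot surgery manifolds $E(n)_K$ with $K$ of bridge number at most $3n$, and for the simply connected elliptic surfaces $E(n)_{p,q}$ with $p\le 3$. The minimal trisections are supported by triangulations. For every simply connected complex surface that is not of general type, the two numbers differ by at most three.

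In contrast, we prove that trisection genus distinguishes $\RP$ from each of its exotic copies. Hence, once non-orientable manifolds are admitted, it is neither a homeomorphism invariant nor additive under connected sum.
\end{abstract}

\section{Introduction}

A \emph{trisection}, in the sense of Gay and Kirby~\cite{GK}, cuts a closed $4$-manifold $M$ into three $4$-dimensional $1$-handlebodies. Any two of them meet in a $3$-dimensional handlebody, and all three meet in a closed \emph{central surface}. The least possible genus of this surface is the \emph{trisection genus} $g(M)$. If $M$ is simply connected, then $g(M)$ is at least the second Betti number $\beta_2(M)$.

Spreer and Tillmann~\cite{ST} showed, with the help of a computer, that the $K3$ surface attains this bound. They deduced the same for all connected sums of copies of $\CP$, $S^2\times S^2$ and $K3$, and found triangulations supporting the minimal trisections. Lambert-Cole and Meier~\cite{LM} then proved $g=\beta_2$ for complete intersections, for cyclic branched covers of $\CP$ and $\mathbb{C}P^1\times\mathbb{C}P^1$, and for the elliptic surfaces $E(n)$; see also~\cite{Iso}. They conjectured this equality for all simply connected complex surfaces. Their families contain only finitely many manifolds of each homeomorphism type. Baykur and Saeki~\cite{BS} found infinite exotic families of bounded trisection genus, without determining the genus. Our first result gives the exact value for such a family.

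\begin{theorem}\label{thm:k3}
There are infinitely many pairwise non-diffeomorphic $4$-manifolds that are homeomorphic to the $K3$ surface and have trisection genus $22$.
\end{theorem}

This is a special case of the next statement. Here $E(n)_K$ is the result of Fintushel--Stern surgery on $E(n)$ with a knot $K$, and $E(n)_{p,q}$ is the elliptic surface with multiple fibres of orders $p$ and $q$; see Section~\ref{ssec:mfds}.

\begin{theorem}\label{thm:main}
Let $M$ be a connected sum of finitely many manifolds, each with either orientation, from the following list:
\begin{enumerate}
\setlength\itemsep{0em}
\item $\CP$ and $S^2\times S^2$;
\item $E(n)_K$, where $n\ge1$ and $K$ has bridge number at most $3n$;
\item $E(n)_{p,q}$, where $n\ge 1$, $\gcd(p,q)=1$ and $p\le 3$.
\end{enumerate}
Then $g(M)=\beta_2(M)$, and every minimal genus trisection of $M$ is supported by a singular triangulation.
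\end{theorem}

Since $K3=E(2)_{1,1}$, this contains Theorems~1 and~2 of~\cite{ST}. Without a restriction on the multiplicities we lose at most three.

\begin{theorem}\label{thm:elliptic}
For all $n,p,q\ge 1$ we have $g(E(n)_{p,q})\le 12n+1$, with equality if $\gcd(p,q)>1$. Every simply connected compact complex surface $M$ that is not of general type satisfies
\[\beta_2(M)\le g(M)\le\beta_2(M)+3.\]
\end{theorem}

A trisection of genus $\beta_2$ yields a handle decomposition without $1$- and $3$-handles~\cite{GK}. Such decompositions were found by Akbulut~\cite{Ak} for $E(1)_{2,3}$, by Monden and Yabuguchi~\cite{MY} for $E(1)_{2,q}$ and for $E(n)_K$ with $K$ a $(2,q)$-torus knot, and by Lee and Yun~\cite{LY} for $E(n)_K$ with $K$ a fibred $2$-bridge knot or a Stallings knot. All of these manifolds are covered by Theorem~\ref{thm:main}. Tange~\cite{Ta} removed the $1$-handles alone for bridge number at most $9n$. As in his work, we cancel the $1$-handles coming from bridges against vanishing cycles. The new point is to do so in three sectors at once.

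\medskip
\textbf{Non-orientable 4-manifolds.} These results suggest that trisection genus might not see the smooth structure at all. Indeed, Lambert-Cole and Meier conjectured that it is additive under connected sum, and observed that it would then be a homeomorphism invariant~\cite{LM}. We show that both statements fail for non-orientable manifolds. As in~\cite{ST}, the genus of a non-orientable central surface is its number of crosscaps.

\begin{theorem}\label{thm:rp4}
Let $M$ be a closed PL $4$-manifold that is homotopy equivalent to $\RP$. If $M$ is not PL homeomorphic to $\RP$, then $g(M)\ge 6$, whereas $g(\RP)=4$.
\end{theorem}

The value $g(\RP)=4$ is from~\cite{ST}. With the above convention, additivity for a non-orientable $Q$ and an orientable $S$ reads $g(Q\# S)=g(Q)+2g(S)$.

\begin{corollary}\label{cor:add}
Let $Q$ be a Cappell--Shaneson fake $\RP$. Then $Q$ and $\RP$ are homeomorphic and have different trisection genera. Moreover, there is a simply connected $4$-manifold $S$ with $g(Q\# S)<g(Q)+2g(S)$.
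\end{corollary}

\textbf{What is not proved.} The conjectures of~\cite{LM} were made for oriented manifolds, and we do not settle them in that setting. For coprime $p,q\ge4$ we determine $g(E(n)_{p,q})$ only to within three, and we say nothing new about surfaces of general type. We also do not know the exact value of $g(Q)$.

\medskip
\textbf{Overview.} Section~\ref{sec:prelims} collects definitions and known results. Section~\ref{sec:construction} builds trisections from $3$-manifolds with toroidal boundary, and triangulations from trisections. Theorems~\ref{thm:k3}--\ref{thm:elliptic} are proved in Section~\ref{sec:elliptic}. Section~\ref{sec:rp4}, which is independent of the two sections before it, contains the proofs of Theorem~\ref{thm:rp4} and Corollary~\ref{cor:add}.

\section{Preliminaries}\label{sec:prelims}

The smooth and PL categories are equivalent in dimensions up to four, and we move freely between them. The \emph{exterior} of a submanifold is the complement of an open tubular neighbourhood.

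\subsection{Elliptic surfaces and knot surgery}\label{ssec:mfds}

The facts in the next two paragraphs can be found in~\cite[Chapters~3 and~8]{GS}.

A Lefschetz fibration over $S^2$ with torus fibres and $12n>0$ vanishing cycles, all non-separating, has total space $E(n)$. This is the fibre sum of $n$ copies of $E(1)$, and $E(2)$ is the $K3$ surface. Let $E^\circ$ be the exterior of a regular fibre in $E(1)$. Every orientation preserving diffeomorphism of the $3$-torus $\partial E^\circ$ extends over $E^\circ$.

Remove neighbourhoods of two regular fibres from $E(n)$, and glue back two copies of $T^2\times D^2$ so that their meridians project to the base circles with degrees $p$ and $q$. The result $E(n)_{p,q}$ depends only on $n$, $p$ and $q$, and its fundamental group is cyclic of order $\gcd(p,q)$. A simply connected compact complex surface that is not of general type is diffeomorphic to $\CP$, $S^2\times S^2$ or some $E(n)_{p,q}$, blown up a non-negative number of times.

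For a knot $K\subset S^3$ with exterior $Y_K$, the manifold $E(n)_K$ is obtained by gluing $Y_K\times S^1$ to the exterior of a regular fibre of $E(n)$. The tori $(\text{meridian of }K)\times S^1$ are glued to fibres, and the longitude of $K$ is glued to the meridian of the removed fibre. Fintushel and Stern~\cite{FS} showed that $E(2)_K$ is homeomorphic to $K3$, and that its Seiberg--Witten invariant is given by the Alexander polynomial of $K$.

Both constructions are instances of the link surgery of~\cite{FS}, which we use in the following form. Let $Y$ be a compact, connected, oriented $3$-manifold whose boundary consists of $n\ge 1$ tori. Define
\[X(Y)=(Y\times S^1)\cup E^\circ\cup\dots\cup E^\circ,\]
with one copy of $E^\circ$ attached to each boundary component by an orientation reversing diffeomorphism. By the extension property of $E^\circ$, the manifold $X(Y)$ does not depend on the gluing maps. Its Euler characteristic is $12n$.

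\subsection{Trisections and triangulations}

\begin{definition}[Trisection]
A \emph{$(g;g_0,g_1,g_2)$-trisection} of a closed connected $4$-manifold is a decomposition $M=H_0\cup H_1\cup H_2$ into $1$-handlebodies of genera $g_0,g_1,g_2$ with disjoint interiors, such that each $H_{ij}=H_i\cap H_j$ is a $3$-dimensional handlebody bounded by the genus $g$ surface $\Sigma=H_0\cap H_1\cap H_2$.
\end{definition}

Indices are read modulo three. If $M$ is non-orientable, then so are all pieces~\cite[Proposition~5]{ST}. The group $\pi_1(M)$ is the quotient of $\pi_1(\Sigma)$ by the boundaries of the discs in the three $H_{ij}$. In particular, it is a quotient of each $\pi_1(H_i)$.

A \emph{singular triangulation} presents $M$ as a set of $4$-simplices, or pentachora, with facets glued in pairs. A \emph{tricolouring} assigns colours $0,1,2$ to the vertices so that in each pentachoron two colours occur twice and one occurs once. It defines a simplicial map from $M$ to a triangle. The triangle is the union of the three dual cells of its vertices. Following~\cite{BHRT,ST}, a trisection is \emph{supported} by the triangulation if, for some tricolouring, it is isotopic to the pull-back of this decomposition.

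\subsection{Three elementary facts}

The first two facts are taken from~\cite[Section~2.3]{ST}.

\begin{lemma}\label{lem:euler}
If the $H_{ij}$ have genus $h$, then $h=\chi(M)-2+g_0+g_1+g_2$. Here $g=h$ if $M$ is orientable, and $g=2h$ otherwise. In particular, if $M$ is simply connected, then $g=\beta_2(M)+g_0+g_1+g_2$.
\end{lemma}

\begin{proof}
Inclusion--exclusion gives $\chi(M)=\sum_i(1-g_i)-3(1-h)+(2-2h)$.
\end{proof}

\begin{lemma}\label{lem:sum}
Trisections of $M$ and $M'$ give a trisection of $M\# M'$ in which the numbers $h,g_0,g_1,g_2$ are added.
\end{lemma}

\begin{proof}
Form the sum along small balls centred on the central surfaces.
\end{proof}

A \emph{cut system} of a $3$-dimensional handlebody is a set of disjoint properly embedded discs that cut it into a single ball. The third fact is classical. We recall the proof to show that orientability plays no role.

\begin{lemma}\label{lem:cut}
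Any two cut systems of a handlebody are joined by a finite sequence of cut systems in which consecutive members are disjoint up to isotopy.
\end{lemma}

\begin{proof}
Isotope the cut systems $\mathcal C$ and $\mathcal C'$ to meet transversely and only in arcs. If they meet, an arc that is outermost in $\mathcal C'$ cuts off a subdisc, which abuts some $D\in\mathcal C$. Surgery on $D$ along this subdisc gives two discs in the ball obtained by cutting along $\mathcal C$. One of them separates the two copies of $D$ in the boundary of the ball. Replacing $D$ by this disc gives a cut system that is disjoint from $\mathcal C$ up to isotopy and meets $\mathcal C'$ in fewer arcs.
\end{proof}

\section{Constructing trisections and triangulations}\label{sec:construction}

\subsection{Transferring discs}

We start from a decomposition into three pieces that need not be handlebodies, and improve it by handing neighbourhoods of discs from one piece to the next. Similar moves appear in the work of Gay~\cite{Gay}, Koenig~\cite{Ko} and Williams~\cite{Wi}.

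Let $M=W_0\cup W_1\cup W_2$, where the $Y_i=W_{i-1}\cap W_i$ are compact $3$-manifolds with common boundary $B=W_0\cap W_1\cap W_2$, and $\partial W_i=Y_i\cup Y_{i+1}$. A \emph{bigon} in $W_i$ is a smooth properly embedded disc $\Delta$ whose boundary consists of a properly embedded arc $\delta\subset Y_i$ and a properly embedded arc $\delta'\subset Y_{i+1}$.

\begin{lemma}\label{lem:transfer}
For each $i$ let $\mathcal D_i$ be a finite set of bigons in $W_i$, such that all members of $\mathcal D_0\cup\mathcal D_1\cup\mathcal D_2$ are pairwise disjoint. Suppose that for each $i$
\begin{enumerate}
\setlength\itemsep{0em}
\item the exterior $W_i'$ of $\mathcal D_i$ in $W_i$ is a $1$-handlebody of genus $g_i$, and
\item the exterior $Y_i'$ in $Y_i$ of the arcs coming from $\mathcal D_{i-1}$ and $\mathcal D_i$ is a handlebody.
\end{enumerate}
Then $M$ has a $(g;g_0,g_1,g_2)$-trisection for some $g$.
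\end{lemma}

\begin{proof}
Let $N_i\subset W_i$ be the union of thin tubular neighbourhoods $\Delta\times D^2$ of the bigons in $\mathcal D_i$, and put $H_i=W_i'\cup N_{i+1}$. Each component of $N_{i+1}$ is a $4$-ball that meets $W_i'$ in the $3$-ball $\delta\times D^2$. Hence $H_i\cong W_i'$.

Since $N_i\cap N_{i+1}=\emptyset$, the set $H_{i-1}\cap H_i$ has three parts. The first is $W'_{i-1}\cap W_i'=Y_i'$. The second is $N_i\cap W_i'$. It consists of the solid tori $\Delta\times\partial D^2$ with $\Delta\in\mathcal D_i$, and these are collars on the annuli $\delta\times\partial D^2\subset\partial Y_i'$. The third is $W'_{i-1}\cap N_{i+1}$. It consists of the balls $\delta'\times D^2$ with $\Delta\in\mathcal D_{i+1}$, and these are $1$-handles attached to $Y_i'$ along discs in $B$.

So $H_{i-1}\cap H_i$ is a handlebody. Its boundary is obtained from $B$ by tubing along the arcs $\delta'$ of all bigons, and this surface is $H_0\cap H_1\cap H_2$.
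\end{proof}

\subsection{Trisections from marked $3$-manifolds}

Let $Y$ be as in Section~\ref{ssec:mfds}. A \emph{tunnel system} is a finite set $\tau$ of disjoint properly embedded arcs in $Y$ whose exterior $V$ is a handlebody. The discs in which the neighbourhood of $\tau$ meets $\partial Y$ are its \emph{feet}.

\begin{definition}[Marking]\label{def:marking}
A \emph{marking of defect $k$} of $Y$ consists of a tunnel system, a cut system $D_1,\dots,D_{m+k}$ of its exterior $V$, and simple closed curves $\gamma_1,\dots,\gamma_m$ in $V\cap\partial Y$, subject to two conditions.
\begin{enumerate}
\setlength\itemsep{0em}
\item[(a)] The curve $\gamma_j$ meets $D_j$ transversely in one point, and misses $D_l$ for $j<l\le m$.
\item[(b)] Each torus of $\partial Y$ has two slopes $a$ and $b$ that meet once, such that the $\gamma_j$ on this torus consist of at most three curves of slope $a$ and at most one of slope $b$.
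\end{enumerate}
\end{definition}

The curves $\gamma_j$ are allowed to intersect each other.

\begin{proposition}\label{prop:marking}
If $Y$ has $n$ boundary tori and a marking of defect $k$, then $X(Y)$ has a $(12n-2+3k;k,k,k)$-trisection.
\end{proposition}

\begin{proof}
\emph{Step 1: completing the marking.} Suppose that a boundary torus $T$ carries fewer than four curves. Choose a curve $\gamma\subset T\cap V$ of a missing slope. Take a short arc in $T\cap V$ that crosses $\gamma$ once and misses all other curves and discs, and push its interior into $V$ to obtain a new tunnel. The new exterior is a handlebody, and the trace of the push gives a disc $D$ that extends the cut system. Inserting $(\gamma,D)$ as pair number $m+1$ gives a marking of the same defect. We may therefore assume that each torus carries exactly four curves, of slopes $a,a,a,b$.

We use three copies of this marking. Let $\tau\times D^2$ be a neighbourhood of the tunnel system, choose distinct interior points $z_0,z_1,z_2\in D^2$, and put $\tau_i=\tau\times\{z_i\}$. The $i$-th marking is the image of the given one under an isotopy of $Y$ taking $\tau$ to $\tau_i$. Write $V_i$ for its handlebody.

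\emph{Step 2: three pieces.} Write $S^2=D_0\cup D_\infty$ as a union of two discs with common boundary $S^1$. Cut $D_0$ along three radii $\rho_0,\rho_1,\rho_2$ into sectors $S_i$, where $S_i$ is bounded by $\rho_i$, $\rho_{i+1}$ and an arc $I_i\subset S^1$.

Let $T$ be a boundary torus of $Y$. For either orientation of $T$, the product $t_a^3t_b$ of right-handed Dehn twists acts on $H_1(T)$ with trace $-1$. Hence $(t_a^3t_b)^3=1$. So there is a Lefschetz fibration $f_T$ over $S^2$ that equals $T\times D_\infty$ over $D_\infty$ and has four critical values in the interior of each $S_i$, whose vanishing cycles along disjoint paths in $S_i$ to $I_i$ have slopes $a,a,a,b$. Its total space is $E(1)$, and $f_T^{-1}(D_0)$ is a copy of $E^\circ$ with boundary $T\times S^1$.

As $X(Y)$ does not depend on the gluing maps, we may orient each $T$ suitably and glue by the identity of $T\times S^1$. Then $X(Y)$ is the union of the three pieces
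\[W_i=(Y\times I_i)\cup\bigcup_T f_T^{-1}(S_i).\]
The intersection $Y_i=W_{i-1}\cap W_i$ is a copy of $Y$ with the collars $f_T^{-1}(\rho_i)$ attached, and $B$ is the union of the fibres over the centre of $D_0$.

\emph{Step 3: the bigons.} Let $F\subset T$ be the union of the feet of $\tau_i$ in $T$. The four curves of the $i$-th marking on $T$ miss $F$. Use them as vanishing cycles to build a Lefschetz fibration over $S_i$ with fibre $T\cap V_i$, and glue in $F\times S_i$. The result has the same vanishing cycles as $f_T^{-1}(S_i)$ up to isotopy, so the two fibrations are isomorphic relative to $T\times I_i$. In this way $F\times S_i$ is embedded fibrewise in $f_T^{-1}(S_i)$. Each tunnel $t\in\tau_i$ now gives a bigon
\[(t\times I_i)\cup(\partial t\times S_i)\subset W_i .\]
Let $\mathcal D_i$ be the set of these bigons. Bigons in different pieces can only meet over the radii, where they are arcs in the $3$-manifolds $f_T^{-1}(\rho_i)$. After small fibrewise isotopies they are disjoint.

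\emph{Step 4: the hypotheses of Lemma~\ref{lem:transfer}.} The exterior $W_i'$ is the union of $V_i\times I_i$ and the Lefschetz fibrations with fibres $T\cap V_i$. It is thus obtained from the $1$-handlebody $V_i\times I_i$ by attaching $2$-handles along the curves $\gamma_j\times\{s_j\}$, for certain $s_j\in I_i$. The cocores of the $1$-handles are the balls $D_l\times I_i$ with $1\le l\le m+k$. By~(a), the $m$-th $2$-handle runs once over the $m$-th $1$-handle, and no other $2$-handle runs over it. This pair cancels without affecting the others. Continuing downwards, all $2$-handles cancel, and $W_i'$ is a $1$-handlebody of genus $k$.

The arcs in $Y_i$ are the arcs of $\tau_{i-1}\cup\tau_i$, continued through the collars by a braid. The braid does not change the homeomorphism type of the exterior. The arcs of $\tau_{i-1}$ are parallel to those of $\tau_i$ along disjoint rectangles, so they are simultaneously boundary parallel in the handlebody $V_i$. Hence $Y_i'$ is a handlebody.

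Lemma~\ref{lem:transfer} now gives a $(g;k,k,k)$-trisection, and $g=12n-2+3k$ by Lemma~\ref{lem:euler}.
\end{proof}

\subsection{Triangulations from trisections}

\begin{proposition}\label{prop:triangulation}
Every $(g;0,0,0)$-trisection is supported by a singular triangulation.
\end{proposition}

\begin{proof}
We construct the dual cell decomposition. For each $i$ choose a non-empty set $\mathcal E_i$ of disjoint properly embedded discs that cut $H_{i,i+1}$ into balls. After finger moves, the boundary curves of the three sets are in general position, they cut $\Sigma$ into discs, and each curve of $\mathcal E_{i+1}$ meets some curve of $\mathcal E_i$.

For $D\in\mathcal E_i$ take a thin regular neighbourhood of $D$ in the $3$-sphere $\partial H_i$, and push its interior into $H_i$. We call the resulting $3$-ball a \emph{wall}. Its boundary meets $H_{i,i+1}$ in two parallel copies of $D$, and meets $H_{i-1,i}$ in a thin boundary parallel annulus along $\partial D$. The walls in $H_i$ are disjoint and separating. They cut the $4$-ball $H_i$ into $4$-balls, which we give the colour $i$.

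The lower-dimensional pieces are balls as well. The handlebody $H_{i,i+1}$ is cut into balls by the copies of the discs of $\mathcal E_i$. These discs cut the annuli coming from $\mathcal E_{i+1}$ into rectangles, which are disjoint and properly embedded in those balls and hence cut them into smaller balls. The discs themselves are cut along disjoint arcs. Finally, the doubled curves cut $\Sigma$ into discs and each other into arcs.

The vertices are the crossings of the doubled curves. Near a vertex, $M$ is $\Sigma\times D^2$ with $D^2$ cut into three sectors, and there are two walls, each the product of an arc with a sector. The two arcs cross once and the two sectors are different. So five $4$-balls meet there, in the same pattern as the dual cells of the vertices of a pentachoron. They are distinct, because walls separate. It follows that every piece is an embedded closed ball, and that the cells containing a given $d$-cell form the face poset of a $(4-d)$-simplex.

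The dual of this cell decomposition is therefore a singular triangulation of $M$. Its vertices inherit colours, and the local description shows that this is a tricolouring. Take a first derived subdivision for which the map to the barycentrically subdivided triangle is simplicial. Then the pre-image of the $i$-th dual cell of the triangle is the union of the dual cells of the vertices of colour $i$. As any two first derived subdivisions are isotopic, the pull-back is isotopic to $H_0\cup H_1\cup H_2$.
\end{proof}

\section{Trisection genus for elliptic surfaces and their knot surgeries}\label{sec:elliptic}

It remains to find markings. Let $N=U\cup U'$ be a genus $k$ Heegaard splitting of a closed oriented $3$-manifold. A link $L\subset N$ is in \emph{bridge position} if it meets each handlebody in $m\ge1$ simultaneously boundary parallel arcs. The arcs in $U$ are the \emph{bridges}.

\begin{lemma}\label{lem:bridge}
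The exterior of $L$ has a tunnel system and a cut system $D_1,\dots,D_{m+k}$ such that the meridians $\gamma_1,\dots,\gamma_m$ of the bridges satisfy condition~(a) of Definition~\ref{def:marking}. If each component of $L$ has at most three bridges, this is a marking of defect $k$.
\end{lemma}

\begin{proof}
The pair $(U',L\cap U')$ can be built from $m$ balls, each containing a diameter, by attaching $m+k-1$ one-handles. Extend the cores of these handles radially to the centres of the balls, and use them as tunnels. What is left of $U'$ after removing $L$ and the tunnels is a collar on the punctured Heegaard surface. So, up to this collar, $V$ is the exterior of the bridges in $U$. This is a handlebody, with a cut system consisting of $m$ bridge discs and $k$ meridian discs of $U$. The curve $\gamma_j$ meets the $j$-th bridge disc once and misses all other discs.
\end{proof}

\begin{lemma}\label{lem:log}
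Every $E(n)_{p,q}$ has a $(12n+1;1,1,1)$-trisection. If $\gcd(p,q)=1$ and $p\le3$, it has a $(12n-2;0,0,0)$-trisection.
\end{lemma}

\begin{proof}
Let $N$ be a Seifert fibred space made of two fibred solid tori whose cores have multiplicities $p$ and $q$. Let $L$ consist of $n$ regular fibres on their common boundary, and let $Y$ be the exterior of $L$. Then $Y\times S^1$ is obtained from $P\times T^2$, where $P$ is a sphere with $n+2$ holes, by filling two boundary components with multiplicities $p$ and $q$. Attaching the copies of $E^\circ$ by fibre preserving maps shows that $X(Y)=E(n)_{p,q}$.

Push one half of each component of $L$ into each solid torus. This is a bridge position with $k=1$ and one bridge per component. The first claim follows from Lemma~\ref{lem:bridge} and Proposition~\ref{prop:marking}.

If $p$ and $q$ are coprime, we may take $N=S^3$. Then $L$ is the $(np,nq)$-torus link, which is a closed braid with $p$ strands in each component. It thus has a bridge position with $k=0$ and $p$ bridges per component, and the second claim follows in the same way.
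\end{proof}

\begin{lemma}\label{lem:knot}
If $K$ has bridge number $m\le 3n$, then $E(n)_K$ has a $(12n-2;0,0,0)$-trisection.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bridge} to $K\subset S^3$, with $k=0$. This gives a handlebody $V\subset Y_K$, discs $D_1,\dots,D_m$ and meridians $\gamma_1,\dots,\gamma_m$. We distribute these meridians over $n$ tori.

Write $\partial Y_K=C\times S^1$, where $C$ is a longitude and $\gamma_j=\{x_j\}\times S^1$. Choose disjoint arcs $A_1,\dots,A_{n-1}\subset C$ such that each of them, and also the complement of their union, contains at most three of the points $x_j$. For each $l$ attach an untwisted band $R_l$ to $C$, along two short intervals around the ends of $A_l$. We choose these intervals to miss the $x_j$ and the projections of the feet. Put
\[Y=Y_K\cup\bigcup_{l}(R_l\times S^1).\]
A collar of $C$ together with the bands is a sphere $P$ with $n+1$ holes, and $Y\cong Y_K\cup(P\times S^1)$. Attaching $n$ copies of $E^\circ$ to $P\times T^2$ by fibre preserving maps gives the exterior of a regular fibre in $E(n)$. Hence $X(Y)=E(n)_K$.

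The boundary of $Y$ consists of tori $C_l\times S^1$ for $1\le l\le n$. For $l<n$ the circle $C_l$ runs along $A_l$ and back along one side of $R_l$. Each torus carries at most three of the meridians.

Let $e_l$ be the cocore of $R_l$, and add the arcs $e_l\times\{1\}$ to the tunnel system. What is left of the annulus $e_l\times S^1$ is a disc $D_{m+l}$. Cutting the new exterior along these $n-1$ discs gives $V$ with collars attached. So the new exterior is a handlebody. After extending the old discs through the collars and moving them off the new ones, $D_1,\dots,D_{m+n-1}$ is a cut system.

For $l<n$ let $\gamma_{m+l}=C_l\times\{z\}$, with $z$ chosen so that this curve misses all feet. It meets $D_{m+l}$ once, and no other curve meets $D_{m+l}$. This gives~(a). Its slope meets the meridional slope once, which gives~(b). We have found a marking of defect zero, and Proposition~\ref{prop:marking} applies.
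\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each manifold on the list has a trisection into three $4$-balls, by~\cite{GK} and Lemmas~\ref{lem:log} and~\ref{lem:knot}. By Lemma~\ref{lem:sum}, so does $M$. Lemma~\ref{lem:euler} shows that $g(M)=\beta_2(M)$, and that every minimal genus trisection consists of three $4$-balls. Now apply Proposition~\ref{prop:triangulation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k3}]
For $r\ge1$, the $(2,2r+1)$-torus knot $K_r$ has bridge number two, so $g(E(2)_{K_r})=22$. Its Alexander polynomial has $2r+1$ non-zero terms. By~\cite{FS}, the manifold $E(2)_{K_r}$ is homeomorphic to $K3$ and has exactly $2r+1$ basic classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elliptic}]
The upper bound is Lemma~\ref{lem:log}. If $\gcd(p,q)>1$, then the fundamental group is non-trivial. Every trisection then has all $g_i\ge1$, and Lemma~\ref{lem:euler} gives $g\ge 12n+1$. The last statement follows from the classification recalled in Section~\ref{ssec:mfds} and Lemmas~\ref{lem:euler} and~\ref{lem:sum}.
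\end{proof}

\section{Trisection genus for exotic projective spaces}\label{sec:rp4}

Meier and Zupan~\cite{MZ} classified the orientable trisections whose $3$-dimensional handlebodies have genus two. We need a non-orientable counterpart when the fundamental group has order two. We use two theorems of Miller and Naylor~\cite{MN} about the non-orientable sphere bundle $S^2\tw S^1$:
\begin{enumerate}
\setlength\itemsep{0em}
\item[(W)] every Heegaard splitting of $S^2\tw S^1$ is obtained from the standard one by stabilisations;
\item[(LP)] every diffeomorphism of $S^2\tw S^1$ extends over $B^3\tw S^1$.
\end{enumerate}

\begin{proposition}\label{prop:unique}
Up to diffeomorphism, there is at most one $(4;1,1,1)$-trisected non-orientable $4$-manifold $M$ with $\pi_1(M)\cong\Z_2$.
\end{proposition}

\begin{proof}
Write $U=H_{12}$, $U_1=H_{01}$ and $U_2=H_{02}$. These are non-orientable handlebodies of genus two, and
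\[\partial H_0=U_1\cup U_2,\qquad \partial H_1=U\cup U_1,\qquad\partial H_2=U\cup U_2\]
are Heegaard splittings of $S^2\tw S^1$. By~(W), for each $i$ there is a two-sided non-separating curve $c_i\subset\Sigma$ that bounds a disc in both handlebodies of $\partial H_i$ and has orientable complement in $\Sigma$.

Put $c=c_0$. Cut $\Sigma$ along $c$ and cap off with two discs $P^+$ and $P^-$, the \emph{scars}. This gives a torus $T$. For $j=1,2$, cutting $U_j$ along the disc bounded by $c$ gives a solid torus $V_j$ with boundary $T$. By~(W), the meridians $\mu_1$ and $\mu_2$ of these solid tori form a basis of $H_1(T)$.

Let $\varphi\colon H_1(\Sigma)\to\Z$ count crossings of $c$, with sign given by the direction of crossing. This is the map to $\pi_1(H_0)\cong\Z$. Hence every cut system $\{D_1,D_2\}$ of $U$ satisfies
\begin{equation}\label{eq:pi1}
\Z/\langle\varphi(\partial D_1),\varphi(\partial D_2)\rangle\cong\pi_1(M)\cong\Z_2 .
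\end{equation}

\emph{Step 1: $c$ is not null-homotopic in $U$, and it meets every curve $d$ that bounds a disc in $U$ and has connected orientable complement in $\Sigma$.}

If $c$ were null-homotopic, it would bound a disc in $U$ by the loop theorem. Then $\varphi$ would extend over $U$, contradicting~\eqref{eq:pi1}. Next, suppose that $d$ misses $c$. Both curves are dual to $w_1(\Sigma)$, so $c\cup d$ separates $\Sigma$. Thus $d$ separates $T$, and bounds a disc there. Since $d$ does not separate $\Sigma$, this disc contains exactly one scar. So $d$ is parallel to $c$, and $c$ is null-homotopic in $U$, a contradiction.

\emph{Step 2: returning arcs and their slopes.}

Fix a hyperbolic metric on $\Sigma$, and represent $c$ and the boundaries of non-separating discs of $U$ by geodesics. Such a boundary $d$ differs from $c$ by Step~1. If it meets $c$, it is cut into essential arcs in the twice-punctured torus $T\setminus(P^+\cup P^-)$. Call an arc \emph{returning} if both ends lie on the same scar. Both scars carry the same number of end points, so $d$ has equally many returning arcs at $P^+$ and at $P^-$.

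A returning arc closes up through its scar to a simple closed curve in $T$. We claim that this curve is essential in $T$. Otherwise the arc, say at $P^+$, cuts a disc off $T\setminus P^+$. As the arc is essential, this disc contains $P^-$. Then no essential returning arc at $P^-$ is disjoint from it, although $d$ has one. This proves the claim, and so each returning arc has a slope in $T$.

Disjoint returning arcs at different scars close up to disjoint curves, and hence have the same slope. Since returning arcs always occur at both scars, \emph{all returning arcs of a family of disjoint curves have the same slope}.

For $j=1,2$, the curve $c_j$ meets $c$ by Step~1. Both curves bound discs in $U_j$, which we may assume to meet only in arcs. An outermost subdisc of the disc bounded by $c_j$ is properly embedded in $V_j$, and its boundary is a closed-up returning arc. So $c_j$ has a returning arc of slope $\mu_j$.

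\emph{Step 3: $U$ has a cut system $\{D_1,D_2\}$ in which each disc meets $c$ exactly twice.}

Extend the discs bounded by $c_1$ and $c_2$ in $U$ to two cut systems, and join these by a sequence as in Lemma~\ref{lem:cut}. If every member of the sequence had a returning arc, the slope would be constant along the sequence by Step~2. But $\mu_1$ and $\mu_2$ are different slopes. So some cut system $\{D_1,D_2\}$ has no returning arcs. Each $\partial D_j$ then crosses $c$ always in the same direction, and
\[|c\cap\partial D_j|=|\varphi(\partial D_j)|.\]

Cutting $\Sigma$ along $\partial D_1\cup\partial D_2$ gives a sphere with four holes. Its oriented boundary yields a relation $\varepsilon_1[\partial D_1]+\varepsilon_2[\partial D_2]=0$ in $H_1(\Sigma)$. Here $\varepsilon_j=\pm2$ if the $1$-handle with cocore $D_j$ is non-orientable, and $\varepsilon_j=0$ otherwise. At least one handle is non-orientable. If, say, only the first is, then $\partial D_1$ has orientable complement and $\varphi(\partial D_1)=0$. It therefore misses $c$, contradicting Step~1. So both handles are non-orientable, and $|\varphi(\partial D_1)|=|\varphi(\partial D_2)|$. By~\eqref{eq:pi1}, the common value is two.

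\emph{Step 4: $U$ is an interval bundle over a once-punctured torus $F$ with $\partial F=c$.}

The oriented boundary of $\Sigma$ cut along $c$ gives $2[c]=0$ in $H_1(\Sigma)$. Hence $c$ is zero in $H_1(U)\cong\Z^2$. Let $x,y$ be the basis of $\pi_1(U)$ dual to $D_1,D_2$. By Step~3, the word read by $c$ contains each of $x,x^{-1},y,y^{-1}$ exactly once. It is non-trivial by Step~1, so after renaming it is $xyx^{-1}y^{-1}$.

Join the two points of $c\cap D_j$ by an arc in $D_j$, and cut $U$ along $D_1\cup D_2$. On the boundary of the resulting ball, the four copies of these arcs and the four arcs of $c$ form a single simple closed curve, because the word is a commutator. This curve bounds an octagon. The ball is the product of the octagon with an interval, and the copies of the $D_j$ lie over alternate sides. Regluing turns the octagon into a once-punctured torus $F$, and the ball into an interval bundle over $F$.

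\emph{Step 5: uniqueness.}

Let $E$ be the result of attaching a $2$-handle to $U$ along $c$. By Step~4, it is an interval bundle over a torus. Its boundary $T$ is connected, so $H_1(T)=\langle\mu_1,\mu_2\rangle$ has index two in $H_1(E)=H_1(F)\cong\Z^2$. This subgroup determines the bundle. Since $E\cup V_j\cong\partial H_j$, we have $H_1(E)/\langle\mu_j\rangle\cong\Z$, and neither $\mu_j$ is divisible by two. Hence
\[H_1(F)=\big\langle \mu_1,\ \tfrac12(\mu_1+\mu_2)\big\rangle .\]

Now take a second trisected manifold $M'$ as in the statement, and mark its data with primes. There is an isomorphism $H_1(F)\to H_1(F')$ with $\mu_j\mapsto\mu_j'$. It is induced by a diffeomorphism $F\to F'$. As it matches the index two subgroups, this lifts to a diffeomorphism of interval bundles $(U,c)\to(U',c')$. The handlebody $U_j$ is determined by the curve $c$ and the slope $\mu_j$, so the map extends over $U_1$ and $U_2$. By~(LP) it extends over $H_0$, $H_1$ and $H_2$.
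\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rp4}]
The manifold $M$ is non-orientable, with $\chi(M)=1$ and $\pi_1(M)\cong\Z_2$. Every trisection has all $g_i\ge1$, and $g=2(g_0+g_1+g_2-1)$ by Lemma~\ref{lem:euler}. So either $g\ge6$, or the type is $(4;1,1,1)$. The standard $\RP$ has a trisection of this type~\cite{ST}, and by Proposition~\ref{prop:unique} no other such $M$ has one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:add}]
The manifold $Q$ is not diffeomorphic to $\RP$~\cite{CS}, but is homeomorphic to it~\cite{HKT}. So $g(Q)\ge6>g(\RP)$. By a theorem of Gompf~\cite{Go}, homeomorphic closed smooth $4$-manifolds, orientable or not, become diffeomorphic after connected sum with sufficiently many copies of $\CP\#\overline{\CP}$. Let $S$ be a sum of such copies with $Q\# S\cong\RP\# S$. Then Lemma~\ref{lem:sum} gives
\[g(Q\# S)=g(\RP\# S)\le 4+2g(S)<g(Q)+2g(S).\qedhere\]
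\end{proof}

\begin{remark}
Miller and Naylor~\cite{MN} asked whether every non-orientable trisection with handlebodies $H_{ij}$ of genus two is either reducible or the standard trisection of $\RP$. By Proposition~\ref{prop:unique} this is true if $\pi_1\cong\Z_2$. It is false in general.

To see this, take the interval bundle over a once-punctured torus that is twisted along $x$ and untwisted along $y$, and let $c$ be the boundary of its zero section. Attach a solid torus with core $u$ along an annulus around a lift of $y$ to the boundary, so that $y=u^2$. The lift meets a meridian disc once, so the result $U$ is a genus two handlebody with $\pi_1(U)=\langle x,u\rangle$. Rerouting the lift of $x^2$ over the solid torus gives curves $\mu_1=x^2u$ and $\mu_2=x^2u^{-1}$, which miss $c$ and meet each other once. Let $U_j$ be the handlebody determined by $c$ and $\mu_j$. The three pairwise unions of $U,U_1,U_2$ are non-orientable and have infinite cyclic fundamental group, so each is $S^2\tw S^1$. Filling them in gives a $(4;1,1,1)$-trisection with $\pi_1\cong\Z_4$, whereas a reducible trisection of this genus has free fundamental group.
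\end{remark}

\end{document}
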